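\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,enumerate,amssymb,mathtools}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\Lb}{\mathcal L}
\newcommand{\bk}{\Bbbk}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\red}{\mathrm r}
\newcommand{\eps}{\varepsilon}
\newcommand{\bo}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\girth}{girth}

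\begin{document}

\title[Weak containment and the approximation property]{Weak containment and the approximation property\\ for Fell bundles over discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abadie, Buss and Ferraro showed that, for Fell bundles over discrete groups, amenability in the sense of Anantharaman-Delaroche is equivalent to Exel's approximation property. We prove that both are equivalent to weak containment for the tensor product of the bundle with one commutative algebra that depends only on the group. Over hyperbolic groups, and over linear groups over global fields, they are equivalent to weak containment for the bundle itself. The latter equivalence fails over every non-exact group, which settles the weak containment problem for discrete groups in the negative. It fails even for a free action of a finitely generated group on a locally compact space.
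\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Hulanicki, a group is amenable exactly when its full and reduced $C^*$-algebras agree. For a Fell bundle $\cB=\{B_g\}_{g\in G}$ over a discrete group, the corresponding identity $C^*(\cB)=C^*_\red(\cB)$ is called the \emph{weak containment property} (WCP). Exel \cite{Ex97} found a sufficient condition for it, the \emph{approximation property} (AP). It asks for a net of finitely supported functions $a_i\colon G\to B_e$, bounded in $\ell^2(G,B_e)$, with
\begin{equation}\label{eq:AP}
\sum_{h\in G}a_i(gh)^*\,b\,a_i(h)\to b\quad\text{in norm, for all }g\in G,\ b\in B_g .
\end{equation}
The main theorem of Abadie, Buss and Ferraro \cite{ABF}, whose last step uses an idea of Ozawa and Suzuki \cite{OS}, identifies the AP with amenability in the sense of Anantharaman-Delaroche (AD-amenability). As a consequence, nuclearity of $C^*_\red(\cB)$ implies the AP. The condition missing from that theorem is the WCP itself. Whether it implies amenability is the \emph{weak containment problem}. For actions it goes back to \cite{AD02}, and for Fell bundles over discrete groups it is recorded as open in \cite{BM}.

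The answer is positive if $G$ is exact and acts, globally or partially, on a \emph{commutative} algebra \cite{Ma,BEW,BFS}. Very recently it was shown to be positive for the action of any discrete group on $\ell^\infty(G)$ \cite{FLZ}; see also \cite{DT}. For general coefficients, the strongest result we know is due to Buss and Ferraro \cite{BF}: $\cB$ has the AP if and only if its diagonal maximal tensor product with every Fell bundle has the WCP. Their test object, like the earlier ones in \cite{Ma,BEW}, is built from the given system and is in general noncommutative. On the negative side, there are non-amenable groupoids with the WCP \cite{Wi,AFS}, and a non-amenable action of the connected group $\mathrm{PSL}_2(\mathbb C)$ on the compact operators with the WCP \cite{BEW}. We know of no earlier counterexample over a discrete group.

Our first goal is to add weak containment to the equivalences of \cite{ABF}. Let $\cF_G$ be the compact space of directed forests with vertex set $G$. In Theorem~\ref{thm:main} we prove, for every Fell bundle over every discrete group, that
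\[
\cB\text{ has the AP}\iff \cB\otimes C(\cF_G)\text{ has the WCP}.
\]
For exact groups the Bernoulli shift can replace $\cF_G$. For a class $\cC$ that contains all free groups, all hyperbolic groups and all linear groups over global fields, no tensor factor is needed:
\[
\cB\text{ has the AP}\iff C^*(\cB)=C^*_\red(\cB).
\]
Nothing is assumed about the unit fibre. To our knowledge this is new already for actions of the free group on two generators.

Our second goal is to show that the tensor factor cannot be removed in general. Over \emph{every} non-exact group there are a Fell bundle and an action that have the WCP but not the AP (Theorem~\ref{thm:nonexact}). For a suitable finitely generated group there is such an action on a commutative algebra (Theorem~\ref{thm:commutative}), so exactness cannot be dropped from the commutative results of \cite{BEW,BFS}. We leave two cases undecided: exact groups outside $\cC$, and global actions of non-exact groups on compact spaces.

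Section~\ref{sec:prelim} collects what we need about weak containment. In Section~\ref{sec:forests} we show that a non-amenable measure preserving action carries, possibly after a Bernoulli extension, a forest with more edges than vertices. In Section~\ref{sec:induced} we use such forests to build covariant representations that do not factor through the reduced crossed product. The point is that along a forest the implementing unitaries can be perturbed freely, and a theorem of Haagerup and St{\o}rmer provides perturbations that almost preserve a given state. Section~\ref{sec:main} combines these results. Sections~\ref{sec:nonexact} and~\ref{sec:commutative} contain the counterexamples and can be read directly after Section~\ref{sec:prelim}.

\section{Weak containment for Fell bundles and actions}\label{sec:prelim}

Groups acting on algebras are discrete, representations are nondegenerate, and $\rtimes$ denotes the full crossed product. A (partial) action has the AP or the WCP if its semidirect product bundle does. A covariant representation is \emph{tempered} if its integrated form factors through the reduced crossed product.

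An action $\alpha$ on a W*-algebra $M$ is \emph{W*AD-amenable} if there is an equivariant conditional expectation $\ell^\infty(G,M)\to M$. By \cite{AD87} this depends only on the action on the centre $Z(M)$. It is equivalent to the existence of finitely supported $a_i\colon G\to Z(M)$ with $\sum_h a_i(h)^*a_i(h)\le 1$ and
\begin{equation}\label{eq:Reiter}
\sum_{h}a_i(h)^*\alpha_g(a_i(g^{-1}h))\to1\quad\text{weak*, for all }g\in G.
\end{equation}
An action on a $C^*$-algebra $A$ is \emph{AD-amenable} if the action on $A''$ is W*AD-amenable. We shall use the following known facts.
\begin{enumerate}[(F1)]
\item A Fell bundle $\cB$ is AD-amenable if and only if it has the AP, if and only if the canonical action on its algebra of kernels $\bk(\cB)$ is AD-amenable. The net in \eqref{eq:AP} can be taken in the unit ball, and the AP is invariant under weak equivalence \cite[Sections 5 and 6]{ABF}.
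\item The WCP is invariant under weak equivalence, and $\cB$ is weakly equivalent to the bundle of the canonical action on $\bk(\cB)$ \cite{AF}.
\item The AP implies the WCP and, if $B_e$ is nuclear, nuclearity of $C^*(\cB)$. For every representation $\rho$ of $\cB$, the representation $B_g\ni b\mapsto\rho(b)\otimes\lambda_g$ factors through $C^*_\red(\cB)$ \cite{Ex17}.
\item An equivariant completely positive contraction induces a contraction of full crossed products \cite[Section 4.1]{BO}. Hence the WCP passes to equivariant retracts. It also passes to subgroups $H$, because $A\rtimes H\subseteq A\rtimes G$ and $A\rtimes_\red H\subseteq A\rtimes_\red G$.
\end{enumerate}

For a compact $G$-space $X$, let $\cB\otimes C(X)$ be the Fell bundle with fibres $C(X,B_g)$ and operations
\[
(b\otimes f)(b'\otimes f')=bb'\otimes f\,(g\cdot f'),\qquad (b\otimes f)^*=b^*\otimes g^{-1}\cdot\bar f\qquad(b\in B_g).
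\]
This is a special case of the diagonal tensor product of \cite{BF}. Sending $k\otimes f$ to the kernel $(r,s)\mapsto k(r,s)\otimes r\cdot f$ gives an isomorphism on the kernels supported in any finite square $E\times E$. It therefore gives an isomorphism
\begin{equation}\label{eq:kernels}
\bk(\cB)\otimes C(X)\cong\bk(\cB\otimes C(X)),
\end{equation}
which takes the diagonal action to the canonical one.

The first half of the next proof is the multiplicative domain argument of \cite{Ma,BEW}.

\begin{lemma}\label{lem:extension}
Let $G$ act on $A\neq0$, let $C(X)\subseteq C(X')$ be a unital equivariant inclusion, and let $(\pi,u)$ be a tempered representation of $A\otimes C(X)$ on $H$. Let $\cU\subseteq\pi(A\otimes C(X))'$ be an amenable group of unitaries with $u_gvu_g^*\in v\,\pi(A)''$ for all $v\in\cU$ and $g\in G$. Then $\pi|_{C(X)}$ extends to an equivariant unital completely positive map $\Phi\colon C(X')\to\Lb(H)$ whose range commutes with $\pi(A\otimes C(X))$ and with $\cU$.
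\end{lemma}
\begin{proof}
The multiplier algebra of $(A\otimes C(X))\rtimes_\red G$ is contained in that of $(A\otimes C(X'))\rtimes_\red G$. Extend $\pi\rtimes u$ from the first to the second by Arveson's theorem, and restrict to $C(X')$. Since $A$, $C(X)$ and $G$ lie in the multiplicative domain, the resulting map has all the required properties except commutation with $\cU$.

Such maps form a convex set, compact in the point-weak* topology. It is invariant under $\Phi\mapsto\Ad v\circ\Phi$ for $v\in\cU$. Indeed, writing $u_gvu_g^*=vm$ with $m\in\pi(A)''$ unitary, we have
\[
u_gv\Phi(f)v^*u_g^*=vm\,\Phi(g\cdot f)\,m^*v^*=v\Phi(g\cdot f)v^*.
\]
As $\cU$ is amenable, there is a fixed point.
\end{proof}

\section{Random forests}\label{sec:forests}

We regard a subset of $G\times G$ as a directed graph with vertex set $G$. It is a \emph{forest} if it has no cycles when directions are ignored; loops and pairs of opposite edges count as cycles. The forests form a closed subset $\cF_G\subseteq\{0,1\}^{G\times G}$, on which $G$ acts by left translation.

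In this section $G$ is countable and acts on a $\sigma$-finite measure space $(\Omega,\mu)$, preserving $\mu$. \emph{We assume throughout that the action on $L^\infty(\Omega)$ is not W*AD-amenable.} Null sets are neglected. The letters $Y$ and $W$ denote subsets of $\Omega$ of finite positive measure, and $(\Sigma,\nu)$ is a compact metrisable $G$-space with an invariant probability measure.

\begin{definition}
A \emph{random forest on $Y\times\Sigma$} is an equivariant measurable map $T\colon\Omega\times\Sigma\to\cF_G$ such that the vertex $h$ is isolated in $T(x)$ whenever $h^{-1}x\notin Y\times\Sigma$. Its \emph{cost} is
\[
\cost(T):=\frac1{\mu(Y)}\int\#\{h\in G:(e,h)\in T(x)\}\,d(\mu\times\nu)(x).
\]
If $\Sigma$ is a point we speak of a random forest on $Y$.
\end{definition}

\subsection{A spectral gap}
Let $[Y]$ be the set of measurable functions $\gamma=c(\gamma,\cdot)\colon Y\to G$ with finite range for which $y\mapsto\gamma y:=c(\gamma,y)y$ is a bijection of $Y$. It is a group with $c(\gamma'\gamma,y)=c(\gamma',\gamma y)c(\gamma,y)$. It acts on $Y\times G$ by $\gamma(y,h)=(\gamma y,c(\gamma,y)h)$, and we write $\kappa$ for the associated unitary representation on $L^2(Y\times G)$. For finite $E\subseteq G$,
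\begin{equation}\label{eq:coefficient}
\langle1_{Y\times E},\kappa(\gamma)1_{Y\times\{e\}}\rangle=\mu\{y\in Y:c(\gamma,y)\in E\}.
\end{equation}

The next lemma is a version of the isoperimetric criterion for equivalence relations \cite{CFW,Kai}. We include a proof because our actions need not be free.

\begin{lemma}\label{lem:gap}
There are a set $Y$ and a list $\gamma_1,\dots,\gamma_k\in[Y]$, permuted by inversion, with $\|\frac1k\sum_i\kappa(\gamma_i)\|<1$.
\end{lemma}
\begin{proof}
Suppose not. Then, for every $W$, the group $[W]$ has almost invariant unit vectors in $L^2(W\times G)$, and hence in $L^1(W\times G)_+$. Fix a finite symmetric set $S\subseteq G$ and $\eps>0$. For $f\in L^1(W\times G)_+$ put $f_y:=f(y,\cdot)$ and
\[
D_W(f):=\sum_{s\in S}\int_{W\cap s^{-1}W}\|f_{sy}-s\cdot f_y\|_1\,d\mu(y).
\]
Given $s\in S$, choose $P\subseteq\Omega$ maximal with $sP\cap P=\emptyset$. Every measurable subset of the complement of $s^{-1}P\cup P\cup sP$ is then $s$-invariant. So $W\cap s^{-1}W$ splits into four pieces, each $s$-invariant or disjoint from its $s$-translate. On each piece the constant $s$ extends to an element of $[W]$: use $s^{-1}$ on the translate in the second case, and $e$ elsewhere. Consequently some $f$ satisfies $D_W(f)<\eps\|f\|_1$.

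Say that $f$ is \emph{normalised on $U$} if $\|f_y\|_1=1_U(y)$. For $a\in\ell^1(G)_+$ and $t>0$, let $a^t$ be $a/\|a\|_1$ if $\|a\|_1>t$ and $0$ otherwise. Then
\[
\int_0^\infty\|a^t\|_1\,dt=\|a\|_1,\qquad\int_0^\infty\|a^t-b^t\|_1\,dt\le3\|a-b\|_1 .
\]
Applying this fibrewise and choosing $t$ suitably, we find $f$ normalised on a non-null set $U\subseteq W$ with $D_W(f)\le3\eps\mu(U)$.

For $f$ normalised on $U$, define $D'_W(f)$ like $D_W(f)$, but with the integrand raised from $1$ to $2$ where exactly one of $y,sy$ lies in $U$. Thus $D_W\le D'_W\le2D_W$. Fix $Y$. By Zorn's lemma and dominated convergence there is a pair $(U,f)$, maximal under extension, with $f$ normalised on $U\subseteq Y$ and $D'_Y(f)\le6\eps\mu(U)$. If $W:=Y\setminus U$ were not null, there would be $f'$ normalised on a non-null $U'\subseteq W$ with $D'_W(f')\le6\eps\mu(U')$. Since $D'_Y(f+f')\le D'_Y(f)+D'_W(f')$, this contradicts maximality. Hence $U=Y$ and $D_Y(f)\le6\eps\mu(Y)$.

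Now let $Y\uparrow\Omega$, $S\uparrow G$ and $\eps\mu(Y)\to0$. The functions $a(h)(y):=f_y(h)^{1/2}$, truncated to large finite subsets of $G$, satisfy \eqref{eq:Reiter}. This contradicts our standing assumption.
\end{proof}

Elements $\beta_1,\dots,\beta_m\in[Y]$ and measurable sets $Y_1,\dots,Y_m\subseteq Y\times\Sigma$ determine an equivariant family of multigraphs $T(x)$ on $G$. For each pair $(h,j)$ with $h^{-1}x\in Y_j$, draw an edge from $h$ to $h\,c(\beta_j,h^{-1}x)^{-1}$, where $c$ ignores the coordinate in $\Sigma$. If these multigraphs have no cycles, then $T$ is a random forest of cost $\sum_j(\mu\times\nu)(Y_j)/\mu(Y)$.

\subsection{Bernoulli extensions}
The following is a weak form of the theorems of Gaboriau--Lyons \cite{GL} and Bowen--Hoff--Ioana \cite{BHI}. Like them, it is proved by percolation.

\begin{proposition}\label{prop:percolation}
Let $\Sigma=[0,1]^G$ with the product Lebesgue measure. For some $Y$ there is a random forest on $Y\times\Sigma$ of cost greater than $1$.
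\end{proposition}
\begin{proof}
Take $Y$ and the list from Lemma~\ref{lem:gap}, and scale $\mu$ so that $\mu(Y)=1$. Replacing the list by all its products of a fixed large length, we may assume that $\|\sum_i\kappa(\gamma_i)\|\le k/100$. Choose independent sets $I_1,\dots,I_k\subseteq[0,1]$ of measure $2/k$, and let $Y^0_i:=\{(y,\sigma)\in Y\times\Sigma:\sigma_e\in I_i\}$. In the multigraph $T^0(y,\sigma)$ determined by the $\gamma_i$ and $Y^0_i$, with $y$ fixed, the possible edges $(h,i)$ are present independently with probability $2/k$.

A possible cycle of length $n$ through $e$ is given by a word $w$ of length $n$ in the $\gamma_i^{\pm1}$ with $c(w,y)=e$. By \eqref{eq:coefficient}, the number of such words has integral at most $(2k/100)^n$ over $Y$. A cycle uses $n$ distinct edges. So the set $B$ of those $x$ for which $e$ lies on a cycle of $T^0(x)$ has measure at most $\sum_{n\ge1}(4/100)^n=1/24$.

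Put $Y_i:=Y^0_i\setminus B$. This deletes every edge whose initial vertex lies on a cycle, so it leaves a forest $T$. The function $d:=\sum_i1_{Y_i^0}$ satisfies $\int d=2$ and $\int d^2\le6$. Hence $\cost(T)=2-\int_Bd\ge2-\sqrt{6/24}=3/2$.
\end{proof}

\subsection{Hyperbolic and linear groups}
\begin{definition}
A group belongs to the class $\cC$ if each of its finitely generated subgroups is isomorphic to a discrete subgroup of a finite product $H_1\times\dots\times H_r$, where each $H_i$ is a hyperbolic group or a group $\SL_d(K)$ with $K$ a local field.
\end{definition}

Since $\GL_d\subseteq\SL_{d+1}$, and rings of $S$-integers are discrete in finite products of local fields, $\cC$ contains every linear group over a global field. Groups in $\cC$ are exact, because hyperbolic and linear groups are \cite{BO,GHW}, and exactness passes to finite products, subgroups and directed unions.

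For these groups the Bernoulli extension is unnecessary. In the hyperbolic case this is close to Bowen's alternative for equivalence relations \cite{Bo}. The estimate for matrices in the proof is a simple form of the avalanche principle of \cite{GoS}.

\begin{proposition}\label{prop:pingpong}
If $G\in\cC$ is finitely generated, then for some $Y$ there is a random forest on $Y$ of cost greater than $1$.
\end{proposition}
\begin{proof}
Let $G\subseteq H_1\times\dots\times H_r$ be discrete. Take $Y$ and the list from Lemma~\ref{lem:gap}, and let $\varrho<1$ be the norm appearing there. Let $\tau$ be the product of $n$ independent, uniformly chosen members of the list, and let $y$ be an independent, uniformly distributed point of $Y$. If $\ell\colon G\to[0,\infty)$ is subadditive, then $\frac1n\ell(c(\tau,y))$ converges almost surely as $n\to\infty$, by Kingman's theorem. By the random ergodic theorem, the limit is a function of $y$ alone and is invariant under the $\gamma_i$. We call it the \emph{rate} of $\ell$.

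\emph{Step 1: a positive rate.} Let $\ell_i$ be the word length on $H_i$, or the logarithm of the operator norm. Here $K^d$ carries the Euclidean norm if $K$ is archimedean and the maximum norm otherwise. The Haar measure of $\{\sum_i\ell_i\le t\}$ grows at most exponentially. As $G$ is discrete, this set contains at most $e^{C(t+1)}$ elements of $G$ for some $C$. By \eqref{eq:coefficient},
\[
\Pr\Big(\sum_i\ell_i(c(\tau,y))\le an\Big)\le e^{C(an+1)/2}\varrho^n,
\]
which tends to $0$ for small $a>0$. So some $\ell_i$ has positive rate on a non-null set. From now on we look only at the factor $H_i$.

If $H_i$ is hyperbolic, put $\ell:=\Delta:=\ell_i$. If $H_i=\SL_d(K)$, let $s_1(g)\ge\dots\ge s_d(g)$ be the absolute values of the diagonal entries in the Cartan decomposition of $g$. The functions $\log\|\wedge^jg\|=\sum_{m\le j}\log s_m(g)$ are subadditive. So the $\log s_m$ have rates, which are non-increasing in $m$, add up to $0$, and are not all zero on our non-null set. Hence, for some $j<d$, both
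\[
\ell(g):=\log\|\wedge^jg\|\quad\text{and}\quad\Delta(g):=\log\big(s_j(g)/s_{j+1}(g)\big)
\]
have positive rate on a common non-null set. In either case we replace $Y$ by a non-null subset, invariant under the list, on which the rates of $\ell$ and $\Delta$ exceed a constant $3\eta>0$.

\emph{Step 2: aligned products are nontrivial.} Call $(g,g')$ \emph{aligned} if $\ell$ and $\Delta$ are at least $3\eta n$ at both $g$ and $g'$, and
\[
\ell(g'g)\ge\ell(g)+\ell(g')-\eta n .
\]
We claim that, for large $n$, if $m\ge2$ and all consecutive pairs in $g_1,\dots,g_m$ are aligned, then $g_m\cdots g_1\ne e$.

Suppose first that $H_i$ is $\delta$-hyperbolic. Put $x_0:=e$, $x_t:=(g_t\cdots g_1)^{-1}$ and $L:=\eta n$, and assume $L>2\delta$. Then $d(x_{t-1},x_t)>2L+2\delta$, and the Gromov products satisfy $(x_{t-1}|x_{t+1})_{x_t}\le L$. If $(x_0|x_t)_{x_{t-1}}\le L+\delta$, then $(x_0|x_{t-1})_{x_t}>L+\delta$, and hyperbolicity forces $(x_0|x_{t+1})_{x_t}\le L+\delta$. By induction this holds for all $t$, so $d(x_0,x_t)$ is strictly increasing.

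In the linear case put $\eps:=e^{-\eta n}$ and assume $\eps\le1/10$. For $g$ in an aligned pair, the Cartan decomposition gives
\[
\wedge^jg=b_g\big(\phi_g(\cdot)v_g+E_g\big),\qquad |b_g|=e^{\ell(g)}\ge\eps^{-3},\quad\|E_g\|\le\eps^3,
\]
with a vector $v_g$ and a functional $\phi_g$ of norm one. Alignment of $(g,g')$ implies $|\phi_{g'}(v_g)|\ge\eps-3\eps^3$. Let $v\neq0$ satisfy $|\phi_g(v)|\ge\frac\eps2\|v\|$. Then $v':=(\wedge^jg)v=b_g\phi_g(v)(v_g+w)$ with $\|w\|\le2\eps^2$. It follows that $\|v'\|>\|v\|$ and $|\phi_{g'}(v')|\ge\frac\eps2\|v'\|$. Iterating, we see that $g_m\cdots g_1$ strictly expands some vector. This proves the claim.

\emph{Step 3: the forest.} Let $\tau'$ be an independent copy of $\tau$. The pair $(\tau',\tau y)$ has the same law as $(\tau,y)$, the rates at $y$ and $\tau y$ agree, and $\tau'\tau$ is a random product of length $2n$. So $(c(\tau,y),c(\tau',\tau y))$ is aligned with probability tending to $1$. Also $\tau^{-1}$ has the same law as $\tau$.

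Hence, for large $n$, there are $\tau_1,\dots,\tau_4\in[Y]$ and $Q\subseteq Y$ with $\mu(Q)>\frac56\mu(Y)$ such that $(c(\tau,y),c(\tau',\tau y))$ is aligned whenever $y\in Q$, $\tau\in\{\tau_a^{\pm1}\}$, $\tau'\in\{\tau_b^{\pm1}\}$ and $a\ne b$. For $j=1,2$ put
\[
\beta_j:=\tau_{2j}\tau_{2j-1},\qquad Y_j:=Q\cap\tau_{2j-1}^{-1}Q\cap\beta_j^{-1}Q .
\]
A cycle in the resulting multigraph would give a nonempty reduced word $w$ in $\beta_1,\beta_2$ and a point $y$ with $c(w,y)=e$. Expand $w$ in the $\tau_a^{\pm1}$. Adjacent letters have different indices, and all points visited lie in $Q$. This contradicts Step 2. So we have a random forest, and its cost exceeds $1$ because $\mu(Y_j)>\frac12\mu(Y)$.
\end{proof}

\section{Covariant representations induced from forests}\label{sec:induced}

In this section $G$ is countable and $\alpha$ is an action of $G$ on $A$ that is not AD-amenable. We keep the letter $\alpha$ for all the actions derived from it.

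\subsection{An enlargement of the bidual}\label{ssec:enlargement}
Since $G$ is countable, $A''$ is a product of invariant summands with $\sigma$-finite centres. One of them, say $M$, is not W*AD-amenable. Write $Z(M)=L^\infty(\Omega_0,\mu_0)$, where $\Omega_0$ is the spectrum and $\mu_0$ comes from a faithful normal state. The Maharam extension is the space $\Omega:=\Omega_0\times\R$ with the action
\[
g(\omega,t):=\Big(g\omega,\ t-\log\frac{d(\mu_0\circ g)}{d\mu_0}(\omega)\Big),
\]
which preserves $\mu:=\mu_0\times e^tdt$. Averaging the translations of $\R$ with an invariant mean gives an equivariant conditional expectation $L^\infty(\Omega)\to Z(M)$. So the action on $L^\infty(\Omega)$ is not W*AD-amenable, and Section~\ref{sec:forests} applies to it.

Let $R$ be the Araki--Woods factor of type $\mathrm{III}_1$ and put
\[
N:=M\bo L^\infty(\R)\bo R,\qquad\text{so that }Z(N)=L^\infty(\Omega).
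\]
The actions on $M$ and $L^\infty(\Omega)$ and the trivial action on $R$ combine to an action on $N$. Indeed, the fibrewise translations of $\Omega$ are implemented by unitaries in $Z(M)\bo\Lb(L^2\R)$, and these commute with $M$.

Being an infinite tensor product of matrix algebras, $R$ is generated by a locally finite group of unitaries. Together with the characters of $\R$, this group generates an amenable group $\cU\subseteq N$ such that
\begin{equation}\label{eq:U}
\cU\subseteq M',\qquad N=(M\cup\cU)'',\qquad\alpha_g(v)\in vM\quad(v\in\cU,\ g\in G).
\end{equation}

\begin{lemma}\label{lem:HS}
If $\varphi,\psi\in N_*^+$ agree on $Z(N)$, then $\inf_v\|\varphi\circ\Ad v-\psi\|=0$, where $v$ runs over the unitaries of $N$.
\end{lemma}
\begin{proof}
Write $N=P\bo R$. Compressing by the support of $(\varphi+\psi)|_P$, we may assume that $P$ is $\sigma$-finite. Let $\tilde N$ be the continuous core of $N$. By the main theorem of \cite{HS}, the infimum equals $\|\hat\varphi-\hat\psi\|$, where $\hat\varphi$ and $\hat\psi$ are functionals on $Z(\tilde N)$ extending $\varphi|_{Z(N)}$ and $\psi|_{Z(N)}$. So it suffices to check that $Z(\tilde N)=Z(N)$.

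The core $\tilde N$ embeds diagonally in $\tilde P\bo\tilde R$, and the dual action on the second factor restricts to the dual action on $\tilde N$. By the relative commutant theorem \cite{CT}, $R'\cap\tilde R=Z(\tilde R)=\mathbb C$. Thus $Z(\tilde N)\subseteq\tilde P\otimes1$ is fixed by the dual action, and so lies in $N$.
\end{proof}

\subsection{Almost invariant vectors}
Fix a random forest $T$ on $Y\times\Sigma$ and scale $\mu$ so that $\mu(Y)=1$. Let $N_\Sigma:=N\bo L^\infty(\Sigma)$ carry the diagonal action. There is an equivariant homomorphism
\[
\iota_T\colon A\otimes C(\cF_G)\to N_\Sigma,\qquad a\otimes f\mapsto a\,(f\circ T).
\]
Let $z_g\in C(\cF_G)$ be the indicator function of the forests containing the edge $(e,g^{-1})$. Then $z'_g:=g\cdot z_g$ indicates the edge $(g,e)$. We use the same symbols for the corresponding central projections of $N_\Sigma$.

\begin{lemma}\label{lem:induction}
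For every $\eps>0$ there are a normal covariant representation $(\pi,u)$ of $N_\Sigma$, a unit vector $\xi$ and unitaries $v_g\in N$ such that, for all $g\in G$,
\[
\langle\xi,\pi(z_g)\xi\rangle=\int z_g\,d(\mu\times\nu),\qquad\|\pi(v_g)u_g\pi(z_g)\xi-\pi(z'_g)\xi\|<\eps .
\]
\end{lemma}
\begin{proof}
Let $L^2(N)$ be the standard form, with conjugation $J$ and canonical implementation $W$ of $\alpha$. Let $\xi_0$ be the vector in the positive cone that represents some normal state extending $\mu|_Y$. Put $q_g:=1_{Y\cap g^{-1}Y}$. The vectors $W_gq_g\xi_0$ and $\alpha_g(q_g)\xi_0$ lie in the positive cone, and they induce the same functional on $Z(N)$ because $\mu$ is invariant. By Lemma~\ref{lem:HS} and the Powers--St{\o}rmer inequality, there is a unitary $v_g\in N$ with
\[
\|v_gJv_gJ\,W_gq_g\xi_0-\alpha_g(q_g)\xi_0\|<\eps .
\]
Let $H:=L^2(N)\otimes L^2(\Sigma)$ and $\xi:=\xi_0\otimes1$. Let $V_g$ be the tensor product of $Jv_gJ\,W_g$ with the Koopman unitary of $g$. It implements $\alpha_g$ on $N_\Sigma$. Since $z_g\le q_g$, multiplication by $z'_g$ gives
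\begin{equation}\label{eq:almost}
\|v_gV_gz_g\xi-z'_g\xi\|<\eps .
\end{equation}

The $V_g$ need not form a representation of $G$, and we use the forest to correct this. Let $\F$ be the free group on the set $G$, with its canonical map $p\colon\F\to G$, and extend $V$ to a representation of $\F$. The partial maps $x\mapsto gx$ with domains $\{z_g=1\}\subseteq\Omega\times\Sigma$ generate a partial action of $\F$, in which a reduced word acts by composition. Let $z_w$ be the indicator of the domain of $w\in\F$, and put $t_w:=V_wz_w$. Then
\[
t_w^*=t_{w^{-1}},\qquad t_wt_{w'}=z_{w^{-1}}t_{ww'} .
\]
Now $z_w(x)=1$ means that $w$ describes a non-backtracking path in $T(x)$ from $e$ to $p(w)^{-1}$. In a forest there is at most one such path. So the $z_w$ with $p(w)=g$ are mutually orthogonal, and $U_g:=\sum_{p(w)=g}t_w$ converges strongly to a partial isometry. Writing $r_g:=U_gU_g^*$, we have
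\[
U_e=1,\quad U_g^*=U_{g^{-1}},\quad U_gU_h=r_gU_{gh},\quad U_gz_g=V_gz_g,\quad U_ga=\alpha_g(a)U_g\ \ (a\in N_\Sigma).
\]

Thus $U$ is a partial representation, and we dilate it (cf.\ \cite{Ab}). Given $g_1,\dots,g_n\in G$, the self-adjoint matrix $P:=(U_{g_i^{-1}g_j})_{i,j}$ satisfies $P^2=DP$, where $D$ is diagonal with entries $\sum_jr_{g_i^{-1}g_j}\ge1$. Taking adjoints shows that $D$ commutes with $P$, so $P=D^{-1}P^2\ge0$. Let $K$ be the Hausdorff completion of the space of finitely supported functions $G\to H$ for the form
\[
\langle\delta_g\zeta,\delta_h\zeta'\rangle:=\langle\zeta,U_{g^{-1}h}\zeta'\rangle .
\]
The formulas $u_g\delta_h\zeta:=\delta_{gh}\zeta$ and $\pi(a)\delta_h\zeta:=\delta_h\alpha_{h^{-1}}(a)\zeta$ define a covariant representation on $K$. Here $\pi$ is bounded because unitaries of $N_\Sigma$ preserve the form, and it is normal because its matrix coefficients on these vectors are normal.

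Identify $H$ with $\delta_eH\subseteq K$, on which $\pi$ is the given representation. The compression of $u_g$ to $H$ is $U_g$, which is isometric on $z_gH$. Therefore $u_gz_g\xi=V_gz_g\xi$, and \eqref{eq:almost} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:cost}
If $(\pi\circ\iota_T,u)$ is tempered for every normal covariant representation $(\pi,u)$ of $N_\Sigma$, then $\cost(T)\le1$.
\end{proposition}
\begin{proof}
Let $\cF'$ be the compact $G$-space of forests in which every edge has been assigned to one of its endpoints, with no vertex receiving two edges. The forgetful map $\cF'\to\cF_G$ is onto: choose a root in each tree and assign each edge to the endpoint farther from the root. Let $p_g^+,p_g^-\in C(\cF')$ indicate that $(e,g^{-1})$ is an edge assigned to $e$, respectively to $g^{-1}$. For every finite $S\subseteq G$,
\begin{equation}\label{eq:assignment}
p_g^++p_g^-=z_g,\qquad\sum_{g\in S}(p_g^++g\cdot p_g^-)\le1 .
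\end{equation}

Take $\pi,u,\xi,v_g$ from Lemma~\ref{lem:induction}. By Lemma~\ref{lem:extension} and \eqref{eq:U}, the representation of $C(\cF_G)$ extends to an equivariant unital completely positive map $\Phi\colon C(\cF')\to\pi(N)'$. Put $\omega(f):=\langle\xi,\Phi(f)\xi\rangle$ and $\zeta_g:=\pi(v_g)u_g\pi(z_g)\xi$. The map $\Phi$ is a $C(\cF_G)$-bimodule map and its range commutes with $\pi(v_g)$. Hence
\[
\omega(p_g^-)=\langle\zeta_g,\Phi(g\cdot p_g^-)\zeta_g\rangle,\qquad
\omega(g\cdot p_g^-)=\langle\pi(z'_g)\xi,\Phi(g\cdot p_g^-)\pi(z'_g)\xi\rangle .
\]
These numbers differ by at most $2\eps$. So \eqref{eq:assignment} gives
\[
\sum_{g\in S}\int z_g\,d(\mu\times\nu)=\sum_{g\in S}\omega(z_g)\le1+2\eps|S|.
\]
Let $\eps\to0$ and then $S\uparrow G$.
\end{proof}

\section{Weak containment and AD-amenability}\label{sec:main}

We can now extend the list of equivalent conditions from \cite{ABF}.

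\begin{theorem}\label{thm:main}
Let $\cB$ be a Fell bundle over a discrete group $G$. Then conditions \textup{(i)--(iv)} are equivalent:
\begin{enumerate}[(i)]
\item $\cB$ is AD-amenable.
\item $\cB$ has the AP.
\item $\cB\otimes C(X)$ has the WCP for every compact $G$-space $X$.
\item $\cB\otimes C(\cF_G)$ has the WCP.
\end{enumerate}
If $G$ is exact, they are also equivalent to
\begin{enumerate}
\item[(v)] $\cB\otimes C([0,1]^G)$ has the WCP.
\end{enumerate}
If $G\in\cC$, they are also equivalent to
\begin{enumerate}
\item[(vi)] $\cB$ has the WCP, that is, $C^*(\cB)=C^*_\red(\cB)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The equivalence of (i) and (ii) is (F1). If $\{a_i\}$ witnesses the AP for $\cB$, then $\{a_i\otimes1\}$ does so for $\cB\otimes C(X)$. Thus (ii) implies (iii), of which (iv), (v) and (vi) are special cases.

It remains to derive (ii) from each of (iv), (v) and (vi), under the stated hypotheses on $G$. By (F1), (F2) and \eqref{eq:kernels}, we may assume that $\cB$ comes from an action on a $C^*$-algebra $A$. Suppose the AP fails. Since the nets in \eqref{eq:AP} can be taken in the unit ball, it then fails for some finitely generated subgroup $H$. The spaces $\cF_H$ and $[0,1]^H$ are $H$-equivariant retracts of $\cF_G$ and $[0,1]^G$. So by (F4) we may assume $G=H$, and use the notation of Section~\ref{sec:induced}.

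In cases (iv) and (v), let $\Sigma=[0,1]^G$ and take $T$ from Proposition~\ref{prop:percolation}. In case (vi), let $\Sigma$ be a point and take $T$ from Proposition~\ref{prop:pingpong}. In all cases $\cost(T)>1$. To contradict Proposition~\ref{prop:cost}, we show that $(\pi\circ\iota_T,u)$ is tempered for every normal covariant representation $(\pi,u)$ of $N_\Sigma$. In case (iv) this holds by hypothesis.

In the other two cases $G$ is exact and $A\otimes C(\Sigma)$ has the WCP. Apply Lemma~\ref{lem:extension} to $C(\Sigma)\subseteq C(\Sigma)\otimes\ell^\infty(G)$. By \eqref{eq:U}, we obtain an equivariant unital completely positive map $\Psi\colon\ell^\infty(G)\to\pi(N_\Sigma)'$. Then $b\otimes f\mapsto\pi(\iota_T(b))\Psi(f)$ is an equivariant completely positive contraction on $A\otimes C(\cF_G)\otimes\ell^\infty(G)$. By (F4) it integrates, together with $u$, to a contraction on the full crossed product. Since $G$ is exact, its action on $\ell^\infty(G)$ has the AP \cite[Theorem 5.1.7]{BO}. Hence so does the action on this tensor product, and its full crossed product is the reduced one. Restricting to $(A\otimes C(\cF_G))\rtimes_\red G$ shows that $(\pi\circ\iota_T,u)$ is tempered.
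\end{proof}

\begin{remark}
Membership of $\cC$ is used only through exactness and Proposition~\ref{prop:pingpong}. If (vi) did not imply (ii) over some exact group, a subgroup of it would have a non-amenable measure preserving action with no random forest of cost greater than $1$ on any $Y$. This is a measured form of von Neumann's problem (cf.\ \cite{GL,BHI}). When $\Omega$ is a point, it describes a non-amenable group without non-abelian free subgroups.
\end{remark}

\section{Fell bundles over non-exact groups}\label{sec:nonexact}

Both counterexamples rest on Kirchberg's theorem that $\Lb(H)\otimes_{\max}C^*(\F)=\Lb(H)\otimes_{\min}C^*(\F)$ for every free group $\F$ \cite{Ki}. Applying this identity to crossed products through an inner action is an idea from \cite{BEW2}. We write $u_w$ for the canonical unitaries in a crossed product by $\F$.

\begin{lemma}\label{lem:Kirchberg}
Let a free group $\F$ act on a set $X$, with permutation representation $\lambda^X$. Then
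\[
\ell^\infty(X)\rtimes\F\to\Lb(\ell^2X)\otimes_{\min}C^*(\F),\qquad fu_w\mapsto f\lambda^X_w\otimes w,
\]
is injective. If $\F$ is countable, every separable subset of $\ell^\infty(X)$ lies in a separable invariant unital $C^*$-subalgebra $D$ for which $D\rtimes\F\to\ell^\infty(X)\rtimes\F$ is injective.
\end{lemma}
\begin{proof}
The conditional expectation $\Lb(\ell^2X)\to\ell^\infty(X)$ is equivariant for $\Ad\lambda^X$. By (F4), $\ell^\infty(X)\rtimes\F$ embeds in $\Lb(\ell^2X)\rtimes\F\cong\Lb(\ell^2X)\otimes_{\max}C^*(\F)$. Now apply Kirchberg's theorem.

For $x\in C_c(\F,\ell^\infty(X))$, consider the infimum of its norms in $D\rtimes\F$ over all separable invariant unital $D$ containing its coefficients. This is a $C^*$-seminorm that dominates the full norm, so it equals the full norm. The infimum is attained, since countably many such $D$ lie in a common one. By treating an $\ell^1$-dense sequence, we can thus enlarge any such $D_n$ to a $D_{n+1}$ that gives the correct norm to all of $C_c(\F,D_n)$. Take $D:=\overline{\bigcup_nD_n}$.
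\end{proof}

\begin{theorem}\label{thm:nonexact}
Let $G$ be a non-exact discrete group. There is a saturated Fell bundle over $G$, with unital unit fibre, that has the WCP but not the AP. There is also an action of $G$ on a $C^*$-algebra $A$ that is not AD-amenable and satisfies $A\rtimes G=A\rtimes_\red G$. If $G$ is countable, both can be chosen separable.
\end{theorem}
\begin{proof}
Choose a surjection $p\colon\F\to G$ from a free group, countable if $G$ is, and let $\F$ act on $G$ through $p$. Let $D$ be $\ell^\infty(G)$ or, in the countable case, a separable subalgebra as in Lemma~\ref{lem:Kirchberg}. The subspaces
\[
B_g:=\overline{\operatorname{span}}\{fu_w:f\in D,\ p(w)=g\}\subseteq D\rtimes\F
\]
form a Fell bundle $\cB$ over $G$, and every fibre contains a unitary. The canonical map $C^*(\cB)\to D\rtimes\F$ is an isomorphism: its inverse comes from the covariant pair formed by $D\subseteq B_e$ and the $u_w\in B_{p(w)}$.

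Represent $C^*(\F)$ faithfully on a Hilbert space $H$. Lemma~\ref{lem:Kirchberg} gives a faithful representation $\rho$ of $C^*(\cB)$ on $\ell^2(G)\otimes H$, and $\rho(B_g)$ maps $\delta_h\otimes H$ into $\delta_{gh}\otimes H$. So the isometry $V(\delta_h\otimes\zeta):=\delta_h\otimes\zeta\otimes\delta_h$ satisfies $V\rho(b)=(\rho(b)\otimes\lambda_g)V$ for $b\in B_g$. By (F3), $\rho$ factors through $C^*_\red(\cB)$. Hence $\cB$ has the WCP.

The homomorphism $D\rtimes\F\to\ell^\infty(G)\rtimes_\red G$ maps $B_e$ into $\ell^\infty(G)$ and $u_w$ to $\lambda_{p(w)}$. Suppose $\cB$ had the AP. The image of its net would satisfy \eqref{eq:AP} for $b=\lambda_g$ and hence, by commutativity, for all $b\in\ell^\infty(G)\lambda_g$. Then $\ell^\infty(G)\rtimes_\red G$ would be nuclear and its subalgebra $C^*_\red(G)$ exact, a contradiction.

For the action take $A:=\bk(\cB)$ and use (F1) and (F2).
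\end{proof}

\section{A counterexample with commutative unit fibre}\label{sec:commutative}

The unit fibre above is far from commutative, since it contains the kernel of $\F\to G$. To obtain a commutative example we replace the $\F$-set $G$ by a sequence of finite graphs, and construct the group afterwards. Three results are needed.

\begin{enumerate}[(a)]
\item \emph{Property FD} \cite{LS}. For a finitely generated free group $\F$, the representations $\ell^2(\F/K)$, with $K$ normal of finite index, are jointly faithful on $C^*(\F)$. Its use for weak containment is due to Willett \cite{Wi}; see also \cite{AFS}.
\item \emph{Osajda's labelling} \cite[Theorem 2.7]{Os}. Let $\Theta_n$ be finite connected graphs of bounded degree, with girth tending to infinity and diameter at most a constant times the girth. After passing to a subsequence, $\Theta=\bigsqcup_n\Theta_n$ has a reduced labelling by a finite set with the following property. The label of a non-backtracking path of length at least $\girth(\Theta_n)/6$ in $\Theta_n$ is the label of no other path in $\Theta$.
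\item \emph{Graphical small cancellation} \cite[Lemma 2.15]{GS}. Suppose a graph $X$ with a reduced labelling satisfies the $Gr'(1/6)$ condition: if $q$ is a subpath of a simple closed path $\gamma$ and $|q|\ge|\gamma|/6$, then every path with the same label as $q$ is the image of $q$ under a label-preserving automorphism. Let $G$ be generated by the labels, with the labels of closed paths as relators. Then each component of $X$ has a label-preserving isometric embedding into the Cayley graph of $G$.
\end{enumerate}
As in \cite{AO,Os}, we shall apply (c) to finite covers of the graphs in (b).

\begin{theorem}\label{thm:commutative}
There is a finitely generated group $G$ with a free partial action on a compact metrisable space, with clopen domains, that has the WCP but not the AP. The same group has a free, cocompact, non-amenable global action on a second countable locally compact Hausdorff space $\tilde X$ such that $C_0(\tilde X)\rtimes G=C_0(\tilde X)\rtimes_\red G$.
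\end{theorem}
\begin{proof}
\emph{Step 1: the covers.} Let $\F\subseteq\SL_2(\mathbb Z)$ be the free group generated by $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and its transpose. The Cayley graphs of its reductions modulo odd primes have girth bounded below, and diameter bounded above, by multiples of the logarithm of the prime. This follows from results of Margulis and Selberg; see \cite{Lu}. So (b) gives labelled Cayley graphs $\Theta_n=\F/N_n$, in which $x$ is joined to $ax$ for each generator $a$.

By Lemma~\ref{lem:Kirchberg}, choose a separable invariant unital $D_0\subseteq\ell^\infty(\Theta)$ with $D_0\rtimes\F\subseteq\ell^\infty(\Theta)\rtimes\F$. We require it to contain $c_0(\Theta)$ and the indicator functions of the following countably many sets:
\begin{itemize}
\item for each generator $a$ and each label, the set of $x$ such that the edge from $x$ to $ax$ carries that label;
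\item for each $w\ne e$, three sets, each disjoint from its own $w$-translate, that together cover all but finitely many $\Theta_n$.
\end{itemize}
The latter sets exist because $w$ has no fixed points in $\Theta_n$ for large $n$. Write $D_0/c_0(\Theta)=C(L)$. Then $\F$ acts freely on $L$. A cluster point of the uniform measures on the $\Theta_n$ is an invariant probability measure on $L$.

For $x\in D_0\rtimes\F$, let $x_n$ be its image in $\Lb(\ell^2\Theta_n)\otimes C^*(\F)$ and $\dot x$ its image in $C(L)\rtimes\F$. Lemma~\ref{lem:Kirchberg} gives $\|x\|=\sup_n\|x_n\|$. The kernel of $x\mapsto\dot x$ is $c_0(\Theta)\rtimes\F$, and the central projections $1_{\Theta_1\cup\dots\cup\Theta_m}$ form an approximate unit for it. Hence $\|\dot x\|=\limsup_n\|x_n\|$.

Let $K\subseteq N_n$ be normal of finite index in $\F$. As an $\F$-set over $\Theta_n$, the product $\Theta_n\times\F/K$ is a disjoint union of copies of $\F/K$. So by (a), $\|x_n\|$ is the supremum of the norms of $x$ on the spaces $\ell^2(\F/K)$, where $D_0$ acts through $\F/K\to\Theta_n$. These norms increase as $K$ decreases. Fix a dense sequence in $D_0\rtimes\F$, and choose $K_n$ so that the supremum is attained within $1/n$ for its first $n$ terms. Put $X_n:=\F/K_n$ and let $\rho_n$ be the representation on $\ell^2(X_n)$. Then
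\begin{equation}\label{eq:norming}
\|\dot x\|=\limsup_n\|\rho_n(x)\|\qquad(x\in D_0\rtimes\F).
\end{equation}

\emph{Step 2: the partial action.} Pull the labelling back to $X:=\bigsqcup_nX_n$. A simple closed path $\gamma$ in $X_n$ has length at least $\girth(\Theta_n)$. By (b), a subpath $q$ with $|q|\ge|\gamma|/6$ has the same projection to $\Theta$ as any path with the same label. The two paths therefore differ by a deck transformation of the regular cover $X_n\to\Theta_n$. So (c) applies, and gives a finitely generated group $G$ with isometric embeddings $j_n\colon X_n\to G$.

Define $\theta_g(x)=x'$ when $x$ and $x'$ lie in the same $X_n$ and $j_n(x')^{-1}j_n(x)=g$. This is a free partial action of $G$ on the set $X$. View $D_0$ inside $\ell^\infty(X)$ and put $D:=c_0(X)+D_0$, so that $D/c_0(X)=C(L)$. For $w\in\F$ and $g\in G$ let
\[
E_{w,g}:=\{x\in X:\theta_g(x)\text{ is defined and equals }wx\}.
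\]
Membership of this set is determined by the label of the path from $x$ to $wx$ given by $w$. So $1_{E_{w,g}}\in D_0$, and for fixed $w$ the nonempty $E_{w,g}$ form a finite partition of $X$. Since the $j_n$ are isometric, the domain of $\theta_g$ is the finite union $\bigcup_{|w|\le|g|}E_{w,g}$.

Thus $\theta$ induces a partial action on $D$ with unital ideals, that is, a partial action with clopen domains on the compact metrisable space $X\sqcup L$. It is free. Indeed, a fixed point of $\theta_g$ in $L$ is fixed by some $w$ with $E_{w,g}\ne\emptyset$, which forces $w=e$ and then $g=e$.

\emph{Step 3: weak containment.} Let $B:=D\rtimes_\theta G$, and let $\rho\colon B\to\prod_n\Lb(\ell^2X_n)$ be the natural representation on $\ell^2(X)$. The isometry $\delta_x\mapsto\delta_x\otimes\delta_{j_n(x)^{-1}}$, for $x\in X_n$, intertwines $\rho$ with $\rho\otimes\lambda$. By (F3), $\rho$ factors through the reduced crossed product. So the WCP will follow once we show that $\rho$ is injective.

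By freeness, $\rho$ is injective on the algebraic crossed product. It is therefore injective on the ideal $I:=c_0(X)\rtimes_\theta G$, which is the closure of an increasing union of finite-dimensional subalgebras of the algebraic crossed product. Moreover, $\rho(I)=\bigoplus_n\Lb(\ell^2X_n)$.

The finite sums $U_w:=\sum_g1_{wE_{w,g}}\delta_g$ satisfy $\rho(U_w)=\lambda^X_w$. Hence they form a unitary representation of $\F$ in $B$ that is covariant for $D$. The resulting map $D\rtimes\F\to B$ is onto, because $1_{wE_{w,g}}U_w=1_{wE_{w,g}}\delta_g$ and finitely many of the sets $wE_{w,g}$ cover the range of $\theta_g$. We obtain homomorphisms
\[
C(L)\rtimes\F\twoheadrightarrow B/I\to\prod_n\Lb(\ell^2X_n)\Big/\bigoplus_n\Lb(\ell^2X_n).
\]
Their composition sends $\dot x$ to the class of $(\rho_n(x))_n$, so it is isometric by \eqref{eq:norming}. Therefore the first map is an isomorphism and the second is injective. It follows that $\rho$ is injective.

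\emph{Step 4: failure of the AP.} If $\theta$ had the AP, then $B$ would be nuclear, and so would $B/I\cong C(L)\rtimes\F$. The invariant measure on $L$ gives a conditional expectation of this full crossed product onto $C^*(\F)$. This is impossible, because $C^*(\F)$ is not nuclear.

\emph{Step 5: globalisation.} Since the domains are clopen, $\theta$ has an enveloping action on a Hausdorff space $\tilde X$ \cite{Ab}. This space is covered by the translates of the compact open set $X\sqcup L$. So it is second countable and locally compact, and the action is free and cocompact. The bundles of $\theta$ and of its enveloping action are weakly equivalent \cite{AF}. By (F1) and (F2), the enveloping action has the WCP and is not amenable.
\end{proof}

\end{document}
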